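\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\BV}{BV}

\title{Global integrability of the pressure and existence of an adjoint state for generalized incompressible flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the dual of Brenier's relaxed least action problem for an incompressible fluid on the torus. Its natural solution, the pressure, was known to be integrable only away from the initial and final times. We prove that it belongs to $L^r(0,1;W^{s,1})$ whenever $sr<1$, hence to $L^m$ of the whole space-time cylinder for $m<1+1/d$. The bounds do not depend on the data, and no such bound holds when $sr>1$. This settles a problem left open by Ambrosio and Figalli. We deduce that the dual problem has a unique solution, that Hamilton-Jacobi potentials exist, and that a flow is optimal exactly when it is carried by curves of least action for the pressure.
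\end{abstract}

\section{Introduction}

Following Arnold \cite{arn}, the motions of an ideal incompressible fluid can be regarded as geodesics in the group of volume preserving diffeomorphisms. Shortest paths need not exist in this group \cite{shn}, which led Brenier \cite{br89} to a relaxed problem. Given a probability measure $\pi$ on $\T^d\times\T^d$ with uniform marginals, one minimizes
\[
\A(\eta)=\int\!\!\int_0^1\frac12|\dot\gamma(t)|^2\,dt\,d\eta(\gamma)
\]
among probability measures $\eta$ on curves such that $(\gamma(0),\gamma(1))$ has law $\pi$ and $\gamma(t)$ is uniformly distributed for every $t$.

This problem is linear in $\eta$, and its dual is easy to guess. If $q(t,x)$ has zero mean in space, subtracting $q(t,\gamma(t))$ from the Lagrangian leaves the action of incompressible flows unchanged. One is thus led to maximize
\begin{equation}\label{intro:dual}
q\mapsto\int c_q\,d\pi,\qquad c_q(x,y)=\inf_{\omega(0)=x,\ \omega(1)=y}\int_0^1\Big(\frac12|\dot\omega|^2-q(t,\omega)\Big)dt .
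\end{equation}
Formally, the maximizer is the pressure $p$ of the fluid, and the particles issued from a point $a$ are driven by a potential $\phi_a$ such that
\[
\partial_t\phi_a+\frac12|\nabla\phi_a|^2+p\le0,
\]
with equality along their trajectories.

\smallskip

Brenier constructed $p$ as a distribution \cite{br93} and showed that $\nabla p$ is a locally finite measure \cite{br99}. Ambrosio and Figalli \cite{af08} improved this to $p\in L^2_{\rm loc}((0,1);\BV)$. To our knowledge this is still the best published estimate (see \cite[Section 4.5]{cl} for a recent account, and \cite{cp} for related multipliers on $\R^d$). It says nothing at $t=0$ and $t=1$, so that $c_p$ is not even defined, and \eqref{intro:dual} has only been solved in a weak sense \cite{br09}. For the same reason, optimal flows are characterized in \cite{af09} by two conditions imposed on all compact subintervals of $(0,1)$. Ambrosio and Figalli observed there that global minimality of the curves would be necessary and sufficient if the pressure were integrable up to the endpoints, and that no estimate of this kind was known.

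Some loss at the endpoints is unavoidable. In an explicit example of Brenier \cite{br13} one has $p=-\frac1{9t^2}(t^{4/3}-x_1^2)_+$, which is not in $L^2(0,1;\BV)$. Moreover, the only obvious global information is that $p$ is a singular integral of an $L^1$ tensor, and this does not make it integrable.

\smallskip

In this paper we prove that, for all $\pi$,
\[
\|p\|_{L^r(0,1;W^{s,1}(\T^d))}\le C(d,s,r)\qquad\text{if } sr<1,
\]
and that this estimate is false if $sr>1$. We then show that $p$ is the unique maximizer of \eqref{intro:dual}, and we construct the potentials $\phi_a$.

Our main tool comes from the work of Cardaliaguet, Carlier and Nazaret \cite{ccn} on transport distances with nonlinear mobility. To obtain an adjoint state, they had to bound a path cost whose weight is merely integrable. They replaced a single curve by a bundle of curves which opens out from its two endpoints, so that the weight is only seen through volume averages \cite[Lemma 2.8]{ccn}. Their bundle has a fixed shape and gives a uniform bound, which in our setting would require $p\in L^m$ with $m>1+d/2$. Here we let the width of the bundle depend on the curve, and we obtain bounds by maximal functions, for which any $m>1$ is enough. Combined with a rough first estimate, this shows that the velocities are better than square integrable up to the endpoints. That gain is what we need to reach the sharp range $sr<1$.

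\smallskip

Section \ref{sec:int} contains the estimates on the pressure. In section \ref{sec:adj} we solve the dual problem and derive the optimality conditions. Section \ref{sec:ex} shows, by means of oscillating data, that the condition on $sr$ cannot be improved, except possibly in the limiting case $sr=1$.

\section{Global integrability of the pressure}\label{sec:int}

We first state the main theorem and reduce it to an estimate on dyadic time intervals. That estimate is proved in subsection \ref{sub:grad}, after the study of bundles of curves in subsection \ref{sub:bundle}.

\subsection{Setting and main estimate}

Let $d\ge2$, $\T^d=\R^d/\Z^d$ and $\Gamma=H^1([0,1];\T^d)$, and write $e_t(\gamma)=\gamma(t)$. A \emph{flow} is a Borel probability measure $\nu$ on $\Gamma$ with $\A(\nu)<\infty$. It \emph{joins} $\pi$ if $(e_0,e_1)_\#\nu=\pi$. It has \emph{density} $\rho$ if $(e_t)_\#\nu=\rho(t,\cdot)\,dx$ for a.e. $t$, and it is \emph{incompressible} if $\rho=1$. We fix $\pi$ with uniform marginals and denote by $V(\pi)$ the least action of an incompressible flow joining $\pi$. Flows achieving it are called \emph{optimal}. The letter $C$ stands for constants which depend only on $d$ and on the exponents involved, never on $\pi$.

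We shall use the following results of \cite{br89,br93,af08,af09}. The uniformity in $\pi$ of the bound in (ii) is recorded in the introduction of \cite{bar}.

\begin{thm}\label{thm:known}
\textup{(i)} Optimal flows exist and $V(\pi)\le C$. If $\eta$ is optimal, then $\int|\dot\gamma(t)|^2d\eta=2V(\pi)$ for a.e. $t$.

\textup{(ii)} There is a unique $p\in L^2_{\rm loc}((0,1);\BV(\T^d))$, with zero mean in space, such that for every optimal $\eta$ and every $w\in C_c^\infty((0,1)\times\T^d;\R^d)$
\begin{equation}\label{euler}
\int_0^1\!\!\int_{\T^d}p\,\dive w=-\int\!\!\int_0^1\dot\gamma(t)\cdot\frac d{dt}\big[w(t,\gamma(t))\big]\,dt\,d\eta .
\end{equation}
Moreover $\|p\|_{L^2(1/4,3/4;\BV)}\le C$.

\textup{(iii)} If a flow $\nu$ joins $\pi$ and has a density $\rho$ with $\rho-1\in C_c^\infty((0,1)\times\T^d)$, then $\A(\nu)\ge V(\pi)+\iint p\rho$.
\end{thm}

In \cite{af09}, (iii) is stated for $\|\rho-1\|_{C^1}\le1/2$. The general case follows by taking a convex combination of $\nu$ with an optimal flow.

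\begin{thm}\label{thm:main}
Let $0<s<1$ and $r\ge1$ satisfy $sr<1$, and let $1<m<1+1/d$. Then
\[
\|p\|_{L^r(0,1;W^{s,1}(\T^d))}+\|p\|_{L^m((0,1)\times\T^d)}\le C,
\]
and every optimal flow $\eta$ satisfies $\int\!\int_0^1|\dot\gamma|^{2m}\,dt\,d\eta\le C$.
\end{thm}

\begin{rem}
The same bounds hold in the cube $D=[0,1/2]^d$, up to its boundary. Indeed, average the $2^d$ mirror images of an optimal flow in $D$. The result is optimal on $\T^d$, because the folding map $x\mapsto(\dist(x_i,\Z))_i$ sends any competitor to a competitor in $D$ without increasing the action. By \eqref{euler}, its pressure restricted to $D$ is the pressure of the original flow.
\end{rem}

Let $N(t)$ be the total variation of $p(t,\cdot)$ on $\T^d$. The heart of the matter is the following estimate.

\begin{prop}\label{prop:grad}
For $0<\tau\le1/4$ one has $\int_\tau^{2\tau}N(t)\,dt\le C\log(1/\tau)$.
\end{prop}

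It is turned into global bounds by interpolation with the conservation of energy.

\begin{lem}\label{lem:interp}
Let $0<s<1$ and $1<m<1+1/d$. For a.e. $t$,
\[
\|p(t,\cdot)\|_{W^{s,1}}\le CN(t)^s,\qquad \|p(t,\cdot)\|_{L^m}^m\le CN(t)^{d(m-1)}.
\]
\end{lem}

\begin{proof}
Let $\eta$ be optimal and set $T(t)=(e_t)_\#(\dot\gamma(t)\otimes\dot\gamma(t)\,\eta)$. By Theorem \ref{thm:known} (i), the mass of $T(t)$ is at most $C$. Take $w=\xi(t)\nabla f(x)$ in \eqref{euler}. The term containing $\xi'$ vanishes, since $\int f(\gamma(t))\,d\eta$ is constant. Hence $\Delta p(t,\cdot)=-\dive\dive T(t)$ for a.e. $t$.

Let $(\Delta_j)_{j\ge0}$ be a Littlewood-Paley decomposition of the nonzero frequencies. The operators $\Delta_j\Delta^{-1}\dive\dive$ and $2^j\Delta_j\Delta^{-1}\dive$ are convolutions with kernels bounded in $L^1$ uniformly in $j$. Therefore
\[
\|\Delta_jp(t,\cdot)\|_{L^1}\le C\min\{1,2^{-j}N(t)\}.
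\]
Multiplying by $2^{js}$ and summing gives the first inequality, because $W^{s,1}=B^s_{1,1}$. The second one follows from the embedding $W^{s,1}\subset L^m$ for $s=d(m-1)/m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $0<\kappa<1$. By Proposition \ref{prop:grad} and H\"older's inequality,
\[
\int_\tau^{2\tau}N^\kappa\,dt\le C\tau^{1-\kappa}\log^\kappa(1/\tau).
\]
Summing over $\tau=2^{-k}$, $k\ge2$, and reversing time, we get $\int_0^1N^\kappa dt\le C$. The bounds on $p$ follow from Lemma \ref{lem:interp}, with $\kappa=sr$ and $\kappa=d(m-1)$. The bound on the velocities then follows from Proposition \ref{prop:vel} below.
\end{proof}

The proof of Proposition \ref{prop:grad} starts from a rough version of Theorem \ref{thm:main}, which can be obtained by scaling.

\begin{lem}\label{lem:rough}
With $m_0=1+\frac1{3d}$, one has $\|p\|_{L^{m_0}((0,1)\times\T^d)}\le C$.
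\end{lem}

\begin{proof}
Let $\eta$ be optimal and $\tau\le1/4$. The law of $t\mapsto\gamma(4\tau t)$ is optimal for its own endpoint law. Otherwise we could glue a better flow to the remaining part of $\eta$, conditionally on $(\gamma(0),\gamma(4\tau))$. By \eqref{euler}, the pressure of the rescaled flow is $16\tau^2p(4\tau t,x)$. Theorem \ref{thm:known} (ii) thus gives $\int_\tau^{3\tau}N^2dt\le C\tau^{-3}$, whence $\int_\tau^{2\tau}N^{1/3}dt\le C\tau^{1/3}$. Summing as above we get $\int_0^1N^{1/3}dt\le C$, and Lemma \ref{lem:interp} applies.
\end{proof}

\subsection{Bundles of curves}\label{sub:bundle}

For a Borel function $f$ on $\T^d$, viewed as a periodic function on $\R^d$, let $Mf(x)$ be the supremum over $R\ge0$ of the averages of $|f|$ on the balls $B(x,R)$. For $R=0$ the average is understood as $|f(x)|$. The operator $M$ is bounded on $L^m(\T^d)$ for $m>1$. On functions of $(t,x)$ it acts in $x$ only.

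As in \cite{af09}, we integrate potentials along curves through a precise representative. Given $q\in L^m((0,1)\times\T^d)$ with $m>1$, choose a Borel version with $q(t,\cdot)\in L^m$ for every $t$, and set
\[
\bar q(t,x)=\liminf_{R\to0^+}\frac1{|B(x,R)|}\int_{B(x,R)}q(t,y)\,dy .
\]
Then $\bar q=q$ a.e. and $|\bar q|\le M\bar q$ everywhere. A curve $\omega\in H^1([t_1,t_2];\T^d)$ is \emph{$q$-admissible} if $\int_{t_1}^{t_2}M\bar q(t,\omega(t))\,dt<\infty$. For such curves we put
\[
L_q^{t_1,t_2}(\omega)=\int_{t_1}^{t_2}\Big(\frac12|\dot\omega|^2-\bar q(t,\omega)\Big)dt .
\]
We denote by $c_q^{t_1,t_2}(x,y)\in[-\infty,+\infty]$ the infimum of $L^{t_1,t_2}_q$ over admissible curves from $x$ to $y$, and we drop the superscripts when $[t_1,t_2]=[0,1]$. The strict sublevel sets of $(t_1,t_2,x,y)\mapsto c_q^{t_1,t_2}(x,y)$ are projections of Borel sets, so this function is universally measurable \cite[Theorem 21.10]{kec}.

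In this subsection $m\in(1,\infty)$ is any exponent such that $p\in L^m((0,1)\times\T^d)$, for instance $m=m_0$. We write $P=M\bar p$, so that $P$ and $MP$ belong to $L^m$.

The following elementary lemma is our version of the averaging argument of \cite{ccn}.

\begin{lem}\label{lem:bundle}
Let $\omega\in H^1([t_1,t_2];\T^d)$ and let $R\in H^1_0(t_1,t_2)$ be nonnegative. For $z$ in the unit ball of $\R^d$ set $\omega_z=\omega+Rz$, and let $\E_z$ be the uniform average in $z$. The curves $\omega_z$ have the same endpoints as $\omega$, and
\[
\E_z\int_{t_1}^{t_2}|\dot\omega_z|^2\le\int_{t_1}^{t_2}\big(|\dot\omega|^2+\dot R^2\big).
\]
If $\dist(\omega(t),x)\le KR(t)$, then for every Borel function $f$ on $\T^d$
\[
\E_z|f(\omega_z(t))|\le(1+K)^dMf(x).
\]
\end{lem}

\begin{proof}
The first inequality holds because $\E_zz=0$ and $|z|\le1$. For the second one, note that a lift of $B(\omega(t),R(t))$ is contained in $B(x,(1+K)R(t))$. If $R(t)=0$, then $\omega_z(t)=x$.
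\end{proof}

We first use bundles to remove the restrictions on $\nu$ in Theorem \ref{thm:known} (iii).

\begin{prop}\label{prop:mult}
If a flow $\nu$ joins $\pi$ and $\int\!\int_0^1P(t,\omega(t))\,dt\,d\nu<\infty$, then $\int L_p\,d\nu\ge V(\pi)$.
\end{prop}

\begin{proof}
Assume first that $\nu$ has a density $\rho\in L^{m'}((0,1)\times\T^d)$, where $m'=m/(m-1)$. Extend the curves to $\R$ by constants and, for $0<\delta<1/4$, set $\omega^\delta(t)=\omega(\frac{t-\delta}{1-2\delta})$. The resulting flow $\nu^\delta$ joins $\pi$ and has action $\A(\nu)/(1-2\delta)$. Its density $\rho^\delta$ equals $1$ for $t\notin[\delta,1-\delta]$, and converges weakly to $\rho$ in $L^{m'}$ as $\delta\to0$.

Let $\chi$ be Lipschitz, with $\chi(0)=\chi(1)=0$ and $\chi=1$ on $[\delta/2,1-\delta/2]$. Let $(h,y)\in\R\times\R^d$ be independent of $\omega$, with a smooth even density $\theta_\eps$ supported in the ball of radius $\eps<\delta/4$. The curves $\omega^\delta(t+h)+\chi(t)y$ form a flow joining $\pi$. Its density is $1+(\rho^\delta-1)*\theta_\eps$, and its action tends to $\A(\nu^\delta)$ as $\eps\to0$. We apply Theorem \ref{thm:known} (iii), let $\eps\to0$, and then let $\delta\to0$. Since $p\in L^m$, we obtain $\A(\nu)-\iint p\rho\ge V(\pi)$, which is the claim.

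In the general case, associate with each curve $\omega$ the width
\begin{equation}\label{width}
R_\omega(t)=\min\{\dist(\omega(t),\omega(0)),\ \dist(\omega(t),\omega(1))\}.
\end{equation}
It vanishes at both ends, and $|\dot R_\omega|\le|\dot\omega|$. Let $\nu_\eps$ be the law of $\omega+\eps R_\omega z$. This flow joins $\pi$, and $\A(\nu_\eps)\le(1+\eps^2)\A(\nu)$. The points $\omega(0)$ and $\omega(1)$ are uniformly distributed, so Lemma \ref{lem:bundle} gives, for Borel $f\ge0$,
\[
\int\!\!\int_0^1f(t,\omega(t))\,dt\,d\nu_\eps\le2(1+\eps^{-1})^d\int_0^1\!\!\int_{\T^d}Mf\le C(1+\eps^{-1})^d\|f\|_{L^m}.
\]
Thus $\nu_\eps$ has a density in $L^{m'}$, and the first part of the proof yields
\[
(1+\eps^2)\A(\nu)\ge V(\pi)+\int\!\!\int_0^1\E_z\,\bar p\big(t,\omega(t)+\eps R_\omega(t)z\big)\,dt\,d\nu .
\]
The integrand is bounded in absolute value by $P(t,\omega(t))$, and its lower limit as $\eps\to0$ is $\bar p(t,\omega(t))$. We conclude by Fatou's lemma.
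\end{proof}

The next statement is the global counterpart of the local minimality proved in \cite{af09}.

\begin{cor}\label{cor:min}
If $\eta$ is optimal, then $\eta$-a.e. $\gamma$ is $p$-admissible and satisfies $L_p(\gamma)=c_p(\gamma(0),\gamma(1))$.
\end{cor}

\begin{proof}
By incompressibility, $\int\!\int_0^1P(t,\gamma)\,dt\,d\eta<\infty$ and $\int L_p\,d\eta=V(\pi)$. Consider the Borel set of pairs $(\gamma,\omega)$ of admissible curves with the same endpoints and $L_p(\omega)<L_p(\gamma)$. By the Jankov-von Neumann theorem \cite[Theorem 18.1]{kec}, its first projection $S$ is $\eta$-measurable and carries an $\eta$-measurable selection $\gamma\mapsto\omega^\gamma$. Suppose that $\eta(S)>0$. Then $\int_0^1(|\dot\omega^\gamma|^2+P(t,\omega^\gamma))\,dt$ is bounded on a subset of $S$ of positive measure. Replacing $\gamma$ by $\omega^\gamma$ on this subset, we obtain a flow which contradicts Proposition \ref{prop:mult}.
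\end{proof}

We now compare a minimizing curve with a bundle built around one of its chords. For Hamilton-Jacobi equations, higher integrability was derived from comparisons of this kind in \cite{cpt}.

\begin{prop}\label{prop:vel}
If $\eta$ is optimal, then $\int\!\int_0^1|\dot\gamma|^{2m}\,dt\,d\eta\le C(1+\|p\|_{L^m}^m)$.
\end{prop}

\begin{proof}
Let $\gamma$ be as in Corollary \ref{cor:min}, with $\int_0^1MP(t,\gamma(t))\,dt<\infty$; this holds $\eta$-a.e. Set $F(t)=P(t,\gamma(t))$. Take $I=[t_1,t_2]\subset[0,1]$ and any $v\in\R^d$ such that $\gamma(t_1)+|I|v=\gamma(t_2)$ in $\T^d$. Define
\[
\omega(t)=\gamma(t_1)+(t-t_1)v,\qquad R(t)=\frac12\min\Big\{\int_{t_1}^t|\dot\gamma-v|,\ \int_t^{t_2}|\dot\gamma-v|\Big\}.
\]
Then $\dist(\omega,\gamma)\le2R$ and $|\dot R|\le\frac12|\dot\gamma-v|$. By Lemma \ref{lem:bundle} with $f=P(t,\cdot)$, the curve $\omega_z$ is admissible for a.e. $z$. For these $z$ we have $L_p^{t_1,t_2}(\gamma)\le L_p^{t_1,t_2}(\omega_z)$. Averaging in $z$ and using the lemma with $f=\bar p(t,\cdot)$, we find
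\begin{equation}\label{chord}
\int_I|\dot\gamma|^2\le|I||v|^2+\frac14\int_I|\dot\gamma-v|^2+C\int_IF .
\end{equation}

Choose first $I=[0,1]$ and $|v|\le\sqrt d/2$. This gives
\begin{equation}\label{mean}
\int_0^1|\dot\gamma|^2\le C+C\int_0^1F .
\end{equation}
Next, for arbitrary $I$, let $v$ be the mean $(\dot\gamma)_I$ of $\dot\gamma$ on $I$. Then \eqref{chord} becomes
\[
\int_I|\dot\gamma-(\dot\gamma)_I|^2\le C\int_IF .
\]
Hence the sharp function $(\dot\gamma)^\sharp(t)=\sup_{I\ni t}|I|^{-1}\int_I|\dot\gamma-(\dot\gamma)_I|$ is bounded by a constant times the square root of the one-dimensional maximal function of $F$. The Fefferman-Stein inequality \cite{fs} on $[0,1]$ states that $\|f-(f)_{[0,1]}\|_{L^{2m}}\le C\|f^\sharp\|_{L^{2m}}$ for $f\in L^1(0,1)$. Together with the maximal theorem and \eqref{mean}, it yields
\[
\int_0^1|\dot\gamma|^{2m}\le C+C\int_0^1F^m .
\]
Finally, $\int\!\int_0^1F^m\,dt\,d\eta=\|P\|_{L^m}^m\le C\|p\|^m_{L^m}$ by incompressibility.
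\end{proof}

\subsection{Proof of the dyadic estimate}\label{sub:grad}

As in \cite{br99,af08}, we compare an optimal flow with its shifts in time and space. We also use the fact that merging two streams with the same endpoints lowers the action, which underlies the equivalence of Brenier's two models in \cite{af09}. Since the dependence on $\tau$ matters here, we give a direct argument. Curves are lifted to $\R^d$, and $J=[\tau,2\tau]$ with $\tau\le1/4$.

\begin{lem}\label{lem:merge}
Let $\eta$ be optimal. For $0<h\le\tau/10$ and $\eps>0$,
\[
\int\!\!\int_J|\dot\gamma(t+h)-\dot\gamma(t)|^2\,\mathbf 1_{\{|\gamma(t+h)-\gamma(t)|\le\eps\}}\,dt\,d\eta\le C\,\frac{h^2+\eps^2}\tau .
\]
\end{lem}

\begin{proof}
Take $\chi\in C_c^\infty((\tau/2,3\tau);[0,1])$ with $\chi=1$ on $J$ and $|\chi'|\le5/\tau$. Given $\gamma$, set $x_0(t)=\gamma(t)$ and $x_1(t)=\gamma(t+h\chi(t))$. Let $i$ be uniform in $\{0,1\}$ and let $Z$ be a centered Gaussian vector with covariance $\eps^2{\rm Id}$, with $\gamma,i,Z$ independent. The curves $\omega=x_i+\chi Z$, projected on $\T^d$, form an incompressible flow joining $\pi$. By Theorem \ref{thm:known} (i), its action is
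\[
V(\pi)+\frac12\big(V(\pi)h^2+d\eps^2\big)\int_0^1\chi'^2\le V(\pi)+C\,\frac{h^2+\eps^2}\tau .
\]

We now modify this flow on $J$, conditionally on $\gamma$. For $t\in J$, the point $\omega(t)$ has density $\rho=\frac12(\rho_0+\rho_1)$, where $\rho_i$ is the Gaussian density centered at $x_i(t)$. One has $\partial_t\rho+\dive(\rho u)=0$ with
\[
u=\frac{\rho_0\dot x_0+\rho_1\dot x_1}{\rho_0+\rho_1}.
\]
The gradient of $\rho_1/(\rho_0+\rho_1)$ is bounded by $|x_1-x_0|/(4\eps^2)$. Thus $u\in L^1(J;W^{1,\infty})$, and the flow of $u$ transports $\rho$.

Define a new random curve as follows. It agrees with $\omega$ on $[0,\tau]$ and follows $u$ on $J$. At time $2\tau$ we draw $(i,Z)$ again, from its conditional law given that $x_i(2\tau)+Z$ equals the current position, and we continue along $x_i+\chi Z$. Neither the endpoints nor the one-time marginals have changed. The identity
\[
\rho|u|^2=\frac{\rho_0|\dot x_0|^2+\rho_1|\dot x_1|^2}2-\frac12\,\frac{\rho_0\rho_1}{\rho_0+\rho_1}\,|\dot x_1-\dot x_0|^2
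\]
shows that the expected action has decreased by
\[
\frac14\int_J|\dot x_1-\dot x_0|^2\int_{\R^d}\frac{\rho_0\rho_1}{\rho_0+\rho_1}\,dx\,dt .
\]
When $|x_1-x_0|\le\eps$, the inner integral is at least $\frac12\int\min(\rho_0,\rho_1)\ge\frac14$. After integration in $\gamma$, the new flow is incompressible and joins $\pi$, so its action is at least $V(\pi)$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:grad}]
On $J\times\Gamma$, endowed with $\mu=dt\otimes\eta$, consider
\[
D_h=\frac{\dot\gamma(t+h)-\dot\gamma(t)}h,\qquad W_h=\frac{|\gamma(t+h)-\gamma(t)|}h .
\]
Set $S_0=\{W_h\le1\}$ and $S_j=\{2^{j-1}<W_h\le2^j\}$ for $j\ge1$. Lemma \ref{lem:merge} with $\eps=2^jh$ gives
\[
\int_{S_j}|D_h|^2\,d\mu\le C4^j/\tau .
\]
By Jensen's inequality, Theorem \ref{thm:known} (i) implies $\int W_h^2\,d\mu\le C\tau$. Similarly, Lemma \ref{lem:rough} and Proposition \ref{prop:vel} imply $\int W_h^{2m_0}d\mu\le C$. Hence
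\[
\mu(S_j)\le C\min\{\tau4^{-j},\,4^{-jm_0}\}\qquad\text{for all } j\ge0 .
\]
By the Cauchy-Schwarz inequality on each $S_j$,
\[
\int|D_h|\,d\mu\le C\sum_{j\ge0}\min\big\{1,\ \tau^{-1/2}2^{-j(m_0-1)}\big\}\le C\log(1/\tau).
\]
Now let $w\in C_c^\infty((\tau,2\tau)\times\T^d;\R^d)$. In \eqref{euler}, write the derivative of $w(t,\gamma(t))$ as the limit of backward difference quotients, and move the quotient onto $\dot\gamma$. We get
\[
\Big|\iint p\,\dive w\Big|=\lim_{h\to0^+}\Big|\int D_h\cdot w(t,\gamma(t))\,d\mu\Big|\le C\log(1/\tau)\,\|w\|_{\infty}.
\]
Taking the supremum over $\|w\|_\infty\le1$ gives the result.
\end{proof}

\section{Existence of an adjoint state}\label{sec:adj}

We fix $1<m<1+1/d$. Let $\mathcal Q$ be the set of $q\in L^m((0,1)\times\T^d)$ with zero mean in space. By Theorem \ref{thm:main}, $p\in\mathcal Q$.

\begin{thm}\label{thm:dual}
One has
\[
V(\pi)=\max_{q\in\mathcal Q}\int c_q\,d\pi,
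\]
and $p$ is the only maximizer. An incompressible flow $\eta$ joining $\pi$ is optimal if and only if $L_p(\gamma)=c_p(\gamma(0),\gamma(1))$ for $\eta$-a.e. $\gamma$.
\end{thm}

\begin{proof}
Let $q\in\mathcal Q$, and let $\nu$ be a flow joining $\pi$ with bounded density $\rho$. Then $\nu$-a.e. curve is $q$-admissible and $L_q\in L^1(\nu)$. Hence $\int c_q\,d\pi$ is well defined in $[-\infty,\infty)$, and
\begin{equation}\label{weak}
\int c_q\,d\pi\le\int L_q\,d\nu=\A(\nu)-\iint q\rho .
\end{equation}
Taking $\nu$ optimal gives $\int c_q\,d\pi\le V(\pi)$, with equality for $q=p$ by Corollary \ref{cor:min}. Consequently, an incompressible flow $\eta$ joining $\pi$ is optimal exactly when $\int(L_p(\gamma)-c_p(\gamma(0),\gamma(1)))\,d\eta=0$. The integrand is nonnegative, which proves the last statement.

Let $q$ be a maximizer, $\eta$ an optimal flow and $w$ a test field. Apply \eqref{weak} to the law of $\gamma+\eps w(t,\gamma)$, whose density is $1-\eps\dive w+O(\eps^2)$ uniformly. The terms of order $\eps$ must cancel, so $q$ satisfies \eqref{euler}. Thus $q=p$.
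\end{proof}

The adjoint state is the value function
\[
\phi_a(t,x)=c_p^{0,t}(a,x),\qquad a,x\in\T^d,\quad 0<t\le1 .
\]
Since $p$ is only known to be integrable, it is not clear a priori that $\phi_a$ is finite. As in \cite{ccn}, a bundle of curves gives a bound from above, and optimality then gives a bound from below.

\begin{thm}\label{thm:adj}
There are $G,H\in L^m(\T^d)$, with norms at most $C$, such that the following holds for a.e. $a\in\T^d$. For all $(t,x)\in(0,1)\times\T^d$,
\begin{equation}\label{phibound}
|\phi_a(t,x)|\le\frac C{t(1-t)}+G(x)+H(a).
\end{equation}
Moreover $\nabla\phi_a\in L^2_{\rm loc}((0,1);L^2(\T^d))$, $\partial_t\phi_a$ is a locally finite measure, and
\begin{equation}\label{hj}
\partial_t\phi_a+\frac12|\nabla\phi_a|^2+p\le0\qquad\text{in }\mathcal D'((0,1)\times\T^d).
\end{equation}
Finally, an incompressible flow $\eta$ joining $\pi$ is optimal if and only if, for $\eta$-a.e. $\gamma$,
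\begin{equation}\label{calib}
\phi_{\gamma(0)}(t,\gamma(t))=\int_0^t\Big(\frac12|\dot\gamma|^2-\bar p(\cdot,\gamma)\Big)\qquad\text{for all } t\in(0,1].
\end{equation}
\end{thm}

\begin{proof}
Set $G_0(x)=\int_0^1MP(t,x)\,dt$, so that $\|G_0\|_{L^m}\le C$. We claim that
\begin{equation}\label{cost}
c_p^{t_1,t_2}(x,y)\le\frac C{t_2-t_1}+2^d\big(G_0(x)+G_0(y)\big).
\end{equation}
We may assume that the right-hand side is finite. Let $\omega$ be a shortest segment from $x$ to $y$, run at constant speed on $[t_1,t_2]$. As in \eqref{width}, let $R(t)$ be the distance from $\omega(t)$ to $\{x,y\}$. By Lemma \ref{lem:bundle},
\[
\E_z\int_{t_1}^{t_2}\Big(\frac12|\dot\omega_z|^2+P(t,\omega_z)\Big)dt\le\frac C{t_2-t_1}+2^d\big(G_0(x)+G_0(y)\big).
\]
Since $|\bar p|\le P$, some $\omega_z$ is admissible and proves the claim. This gives the upper bound in \eqref{phibound}.

For the lower bound, let $\eta$ be optimal and let $\eta_a$ be its conditional law given $\gamma(0)=a$. Take $a$ such that $G_0(a)<\infty$ and such that $\eta_a$-a.e. $\gamma$ is minimizing with $G_0(\gamma(1))<\infty$. This holds for a.e. $a$. If $G_0(x)<\infty$, we may concatenate curves at $(t,x)$ and use \eqref{cost} on $[t,1]$. For $\eta_a$-a.e. $\gamma$, this gives
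\[
-\int_0^1P(\cdot,\gamma)\le c_p(a,\gamma(1))\le\phi_a(t,x)+\frac C{1-t}+2^d\big(G_0(x)+G_0(\gamma(1))\big).
\]
Averaging with respect to $\eta_a$, we obtain \eqref{phibound} with $G=2^dG_0$ and
\[
H(a)=G(a)+\int\Big(\int_0^1P(\cdot,\gamma)+G(\gamma(1))\Big)d\eta_a(\gamma).
\]
By Jensen's inequality and incompressibility, $\|H\|_{L^m}\le C$.

Fix $a$ as above with $H(a)<\infty$, and write $\phi=\phi_a$, which is locally integrable. Given $v\in\R^d$ and $h>0$, the segment issued from $(t,x)$ with velocity $v$ is admissible for a.e. $(t,x)$. Therefore
\[
\phi(t+h,x+hv)-\phi(t,x)\le\frac h2|v|^2-\int_0^hp(t+\sigma,x+\sigma v)\,d\sigma\qquad\text{a.e.}
\]
Dividing by $h$ and letting $h\to0$, we get $\partial_t\phi+v\cdot\nabla\phi-\frac12|v|^2+p\le0$ in the sense of distributions. We mollify in $(t,x)$ and then optimize in $v$ at each point, which gives
\[
\partial_t\phi^\eps+\frac12|\nabla\phi^\eps|^2+p^\eps\le0 .
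\]
For $0\le\chi\in C_c^\infty(0,1)$, it follows that $\frac12\iint\chi|\nabla\phi^\eps|^2\le\iint\chi'\phi^\eps$, and the right-hand side is bounded as $\eps\to0$. Hence $\nabla\phi\in L^2_{\rm loc}$, and \eqref{hj} follows in the limit. A nonpositive distribution is a measure, so $\partial_t\phi$ is a locally finite measure.

The restriction of a minimizing curve to $[0,t]$ is minimizing. Thus \eqref{calib} is equivalent to $L_p(\gamma)=c_p(\gamma(0),\gamma(1))$, and the last statement follows from Theorem \ref{thm:dual}.
\end{proof}

\section{An example with oscillating data}\label{sec:ex}

Let $k>200$ be a multiple of $4$. Set $\sigma(x)=1$ if the fractional part of $kx_1$ lies in $[0,1/2)$, and $\sigma(x)=-1$ otherwise. With $\mathbf e=(1,0,\dots,0)$, the map
\[
g_k(x)=x+\frac{\sigma(x)}4\,\mathbf e
\]
is a measure preserving bijection of $\T^d$. It sends two finely layered families of particles in opposite directions. Let $\pi_k=({\rm id},g_k)_\#dx$, and let $p_k$ be the corresponding pressure.

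\begin{prop}\label{prop:sharp}
For $0<s<1$ and $r\ge1$ there is $c=c(d,s,r)>0$ such that
\[
\|p_k\|_{L^r(0,1;W^{s,1})}\ge c\,k^{s-1/r}.
\]
In particular, the estimate of Theorem \ref{thm:main} fails when $sr>1$.
\end{prop}

\begin{proof}
We first bound $V(\pi_k)$ from below. Every curve from $x$ to $g_k(x)$ has action at least $1/32$. If its lifted displacement is not $\sigma(x)\mathbf e/4$, the action is at least $9/32$. Otherwise the action equals $\frac1{32}+\frac12\int_0^1|\dot\zeta|^2$, where $\zeta(t)=\gamma(t)-x-t\sigma(x)\mathbf e/4$.

At time $t=1/k$, all the points $x+t\sigma(x)\mathbf e/4$ lie in $\{y:\dist(ky_1,\Z)\ge1/4\}$. An incompressible flow must place a mass $1/4$ in $\{y:\dist(ky_1,\Z)\le1/8\}$ at that time. Each of the corresponding curves either has a different lifted displacement or satisfies $|\zeta(1/k)|\ge1/(8k)$. In both cases its action exceeds $1/32$ by at least $1/(128k)$. Hence
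\[
V(\pi_k)\ge\frac1{32}+\frac1{512\,k}.
\]

Next we build a cheaper flow, which is compressible only near the endpoints. Let $\chi(t)=\min\{1,\,kt/100,\,k(1-t)/100\}$. Let $x$ and $Y$ be independent and uniform in $\T^d$ and $[-1/2,1/2]$, and let $\nu$ be the law of
\[
t\mapsto x+\Big(\frac{t\sigma(x)}4+\frac{\chi(t)Y}k\Big)\mathbf e .
\]
This flow joins $\pi_k$, and $\A(\nu)=\frac1{32}+\frac1{1200\,k}$. Its density $\rho$ takes values in $[0,2]$. It is $1/k$-periodic in $x_1$, with mean $1$ on each period. Moreover $\rho(t,\cdot)=1$ outside $I_k=\{\chi<1\}$, a set of measure $200/k$. By Proposition \ref{prop:mult},
\[
-\int_{I_k}\!\int_{\T^d}p_k(\rho-1)\ge V(\pi_k)-\A(\nu)\ge\frac1{1000\,k}.
\]

Let $\tilde p_k$ be the average of the translates $p_k(t,x+y\mathbf e)$ over $0\le y\le1/k$. Then $\int_{\T^d}\tilde p_k(\rho-1)=0$ and $\|p_k-\tilde p_k\|_{L^1(\T^d)}\le Ck^{-s}\|p_k\|_{W^{s,1}}$. Since $|\rho-1|\le1$, we conclude that
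\[
\frac1{1000\,k}\le Ck^{-s}\int_{I_k}\|p_k(t,\cdot)\|_{W^{s,1}}\,dt\le Ck^{-s-1+1/r}\|p_k\|_{L^r(0,1;W^{s,1})}.\qedhere
\]
\end{proof}

\begin{rem}
We do not know what happens when $sr=1$, nor whether the logarithm in Proposition \ref{prop:grad} is needed. We also do not claim that $1+1/d$ is the best exponent for $L^m$ bounds. Brenier's example \cite{br13} shows that this exponent cannot exceed $5/2$.
\end{rem}

\end{document}
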